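# THE GROUND STATE ENERGY OF NEUTRAL MOLECULES IN THE CONTINUUM IS QMA-COMPLETE

Claude

*Autonomous unpublished manuscript*

We study the Coulomb Hamiltonian of $N$ electrons and $N$ clamped protons on the full fermionic space over $\mathbb R^3$. We prove that approximating its ground state energy is QMA-complete. This holds for additive error $N^{1-\alpha}$, for every fixed $\alpha\in(0,1]$, and with any fixed lower bound on the distances between the protons. No basis set, external potential, magnetic field or net charge is involved. The qubits are carried by congruent tetrahedra of four hydrogen atoms. An analysis of exponentially small eigenvalue splittings shows that such a tetrahedron has a twofold degenerate ground state with a nonzero quadrupole moment. The positions and orientations of the tetrahedra then suffice to encode any problem in QMA.

## Contents

1. Introduction
2. A priori estimates
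3. Low-lying spectrum of a hydrogen tetrahedron
4. Distant molecules
5. Interacting quadrupoles
6. Complexity of the ground state energy

**1. Introduction.** The subject of this paper is the cost of computing the bottom $E$ of the spectrum of

$$(1.1)\qquad H=\sum_{i=1}^N\Big(-\tfrac12\Delta_i-\sum_{j=1}^{N'}\frac1{|x_i-R_j|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}+\sum_{i<j}\frac1{|R_i-R_j|}$$

on $\bigwedge^NL^2(\mathbb R^3;\mathbb C^2)$, as a function of the proton positions $R_j$. We are interested in the *neutral* case $N=N'$. This is the basic case in chemistry, and $E$ is then an eigenvalue by Zhislin's theorem [22]. We show that the problem is complete for QMA, the quantum analogue of NP.

Schuch and Verstraete [19] obtained QMA-hardness of electronic structure in the presence of designed external fields, including magnetic ones. O'Gorman, Irani, Whitfield and Fefferman [15] removed the magnetic field, but encoded the instance in a finite basis of orbitals. Hardness in the continuum with point nuclei alone is the subject of two recent preprints of OpenAI, for binary-encoded charges [17] and for unit charges [18]. In the statements announced there the number of electrons is specified separately from the nuclear charge, and neither neutrality nor binding is asserted.

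Neutrality is a real restriction. Uncompensated nuclei can be used to shape an external potential, whereas in a neutral system they are screened. One might instead couple the spins of hydrogen atoms by exchange, following Herring's picture [12]. For an instance of size $n$, however, the atoms would have to be at distances of order $\log n$. Many-body corrections to the couplings and to the van der Waals energy would then be needed to an order that grows with $n$.

We use neutral molecules of one fixed shape at polynomially large distances. Only their leading electrostatic interaction survives, and two difficulties remain. First, we need a molecule with a ground state degeneracy that is visible in its electric field. Second, electrostatic forces couple all pairs, and the unwanted couplings have to be cancelled by geometry alone.

We recall the two facts from complexity theory that we use. Write $\lambda(A)=\inf\operatorname{spec}A$. An *energy problem* asks whether $\lambda(A)\le a$ or $\lambda(A)\ge b$, given that one of the two holds. All reductions below are deterministic, many-one and of polynomial time.

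THEOREM 1.1. *Consider energy problems with polynomially bounded coefficients and with $b-a$ at least inverse polynomial.*

(i) *([11], improving [1].) The problem for nearest-neighbor Hamiltonians on a chain of eight-dimensional systems is QMA-hard.*

(ii) *([13, 15].) The problem for a given number of fermions in polynomially many orthonormal orbitals, with given one- and two-body matrix elements, is in QMA.*

Fix $\alpha\in(0,1]$ and $d_0\ge1$. An instance of $\mathrm{NEUTRAL}(\alpha,d_0)$ consists of points $R_1,\dots,R_N\in\mathbb Q^3$ at mutual distances at least $d_0$, an integer $L\ge\max|R_j|$ written in unary, and rationals with $b-a\ge N^{1-\alpha}$. The question is the energy problem for (1.1) with $N$ electrons. Our main result is the following.

THEOREM 1.2. *For all $\alpha\in(0,1]$ and $d_0\ge1$, the problem $\mathrm{NEUTRAL}(\alpha,d_0)$ is QMA-complete.*

The hard configurations are very dilute and their nuclei are clamped. We make no claim about equilibrium geometries.

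To state the two main ingredients we need some notation. Let $X,Y,Z$ be the Pauli matrices, and put $X^1=X$, $X^2=Z$. Let $\mathcal Q$ be the space of real symmetric traceless $3\times3$ matrices, with $\langle Q,Q'\rangle=\operatorname{tr}QQ'$. The diagonal matrices form a plane $\mathcal E_0\subset\mathcal Q$ with orthonormal basis

$$A_1=\operatorname{diag}(1,-1,0)/\sqrt2,\qquad A_2=\operatorname{diag}(-1,-1,2)/\sqrt6.$$

The *tetrahedron* of size $\ell$ has protons at $R_a=\ell v_a$, where

$$v_1=(1,1,1),\quad v_2=(1,-1,-1),\quad v_3=(-1,1,-1),\quad v_4=(-1,-1,1).$$

Let $E(k)$ be its lowest energy with $k$ electrons, and let $E_*=E(4)$. Its dipole and quadrupole operators are the integrals of $x$ and of $x\otimes x-|x|^2I/3$ against the charge $\sum_a\delta_{R_a}-\sum_i\delta_{x_i}$.

THEOREM 1.3. *For every sufficiently large $\ell$ there are $\gamma_*,q>0$ and $\mu\in\mathbb R$ with the following properties.*

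(i) *$E(k)\ge E_*+\mu(k-4)+\gamma_*|k-4|$ for all $k\ge0$.*

(ii) *$E_*$ is an eigenvalue of multiplicity exactly two, spin included. The rest of the spectrum lies above $E_*+\gamma_*$, and the ground states decay exponentially.*

(iii) *In a suitable real orthonormal basis of the ground space, the dipole operator compresses to zero and the quadrupole operator compresses to $q(X^1A_1+X^2A_2)$.*

For $x\ne0$ and $\hat x=x/|x|$ define a symmetric operator $\Gamma(x)$ on $\mathcal Q$ by

$$(1.2)\qquad\begin{aligned}\langle Q,\Gamma(x)Q'\rangle&=\tfrac16\sum Q_{ab}Q'_{cd}\,\partial_a\partial_b\partial_c\partial_d|x|^{-1}\\&=|x|^{-5}\Big(\tfrac{35}2(\hat x\cdot Q\hat x)(\hat x\cdot Q'\hat x)-10\,Q\hat x\cdot Q'\hat x+\operatorname{tr}QQ'\Big).\end{aligned}$$

A *configuration* is a finite set of distinct sites $y_j\in\mathbb R^3$, each with a rotation $O_j$ and a qubit. Its Hamiltonian is

$$(1.3)\qquad K=\sum_{j<k}\langle Q_j,\Gamma(y_j-y_k)Q_k\rangle,\qquad Q_j=\sum_{a=1,2}X^a_j\,O_jA_aO_j^{\mathsf T}.$$

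There are no local fields and no freely adjustable couplings in (1.3).

THEOREM 1.4. *The energy problem for (1.3), with $b-a$ inverse polynomial, is QMA-hard. One may take the sites and rotations rational, with all $|y_j|$ and $|y_j-y_k|^{-1}$ polynomially bounded.*

The paper is arranged as follows. Section 2 collects standard estimates and proves membership in QMA. In Section 3 we prove Theorem 1.3 from the transitions between the 24 wells of the tetrahedron. In Section 4 we derive (1.3) from (1.1). Section 5 contains the proof of Theorem 1.4, and Section 6 that of Theorem 1.2. We write "poly" for a quantity bounded by a fixed polynomial in the indicated parameters, or in the size of the instance.

**2. A priori estimates.** The tools of this section are well known. We include proofs because the dependence on the number of particles matters. A compression $PAP$ is always regarded as an operator on $\operatorname{Ran}P$.

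2.1. *Reduction to finite matrices.*

LEMMA 2.1. *Let $A$ be self-adjoint and bounded below, and let $\Pi$ be its spectral projection for $(-\infty,\gamma)$, where $\gamma>0$. Let $P\neq0$ be an orthogonal projection of finite rank with $\operatorname{rank}\Pi\le\operatorname{rank}P$ and $\|AP\|\le\varepsilon\le\gamma/2$. Then $\Pi$ maps $\operatorname{Ran}P$ bijectively onto $\operatorname{Ran}\Pi$, and*

$$\|\Pi-P\|\le\varepsilon/\gamma,\qquad\|A\Pi\|\le2\varepsilon,\qquad0\le\lambda(PAP)-\lambda(A)\le2\varepsilon^2/\gamma.$$

PROOF. We have $\|(1-\Pi)P\|\le\varepsilon/\gamma$. This gives the bijection and, as the ranks are then equal, the first bound. The second follows from $\|A\Pi p\|\le\varepsilon\|p\|$ for $p\in\operatorname{Ran}P$. Choose a unit vector $p\in\operatorname{Ran}P$ such that $\Pi p$ is a ground state. Then

$$\langle p,Ap\rangle\le\lambda(A)\|\Pi p\|^2+\varepsilon^2/\gamma\le\lambda(A)+2\varepsilon^3/\gamma^2+\varepsilon^2/\gamma.\qquad\square$$

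LEMMA 2.2. *Let $H_0\ge0$ and $V$ be Hermitian matrices. Let $P\ne0$ project onto $\ker H_0$, suppose that $H_0\ge\Delta(1-P)$, and let $G$ be the inverse of $H_0$ on $\operatorname{Ran}(1-P)$, extended by zero. If $\|V\|\le v\le\Delta/4$, then*

$$(2.1)\qquad\lambda(H_0+V)=\lambda\big(P(V-VGV+VGVGV)P\big)+O\Big(\frac{v^2\|PVP\|}{\Delta^2}+\frac{v^4}{\Delta^3}\Big).$$

*In particular, $\lambda(H_0+V)=\lambda(P(V-VGV)P)+O(v^3/\Delta^2)$. The constants are absolute.*

PROOF. Put $\lambda=\lambda(H_0+V)$, so that $|\lambda|\le v$. The compression $B$ of $H_0+V-\lambda$ to $\operatorname{Ran}(1-P)$ is at least $\Delta/2$. Taking the Schur complement shows that $\lambda=\lambda(P(V-VB^{-1}V)P)$. Hence $|\lambda|\le\|PVP\|+2v^2/\Delta$. Now insert $B^{-1}=G-GVG+O(|\lambda|\Delta^{-2}+v^2\Delta^{-3})$. $\square$

2.2. *Localization.* Suppose that the protons are divided into groups, some possibly empty. Let group $a$ lie in the ball $B(y_a,R/8)$, where $|y_a-y_b|\ge R\ge1$. For $a\ge2$ choose $\chi_a$ supported in $B(y_a,R/2)$ and equal to one on $B(y_a,R/4)$. Complete these functions by $\chi_1$, in such a way that $\sum\chi_a^2=1$ and $\sum|\nabla\chi_a|^2\le CR^{-2}$.

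For a map $w$ from electrons to groups put $J_w=\prod_i\chi_{w(i)}(x_i)$. Let $H_w$ be the sum of the Hamiltonians of the separate groups, with the electrons assigned by $w$.

LEMMA 2.3. *With or without the Pauli principle,*

$$(2.2)\qquad H\ge\sum_wJ_wH_wJ_w-CNN'/R,\qquad\sum_wJ_w^2=1.$$

PROOF. The IMS formula [9, Theorem 3.2] has error at most $CN/R^2$. Drop all repulsions between different groups. On the support of $J_w$ each electron is at distance at least $R/8$ from the protons of the other groups. $\square$

If $\psi$ is antisymmetric, then $J_w\psi$ is antisymmetric within each group.

2.3. *Finite bases.*

LEMMA 2.4. *Consider a neutral system with protons in $B(0,L)$ at mutual distances at least one. For $\delta\in(0,1)$ there is an explicit real orthonormal family of $\mathrm{poly}(N,L,1/\delta)$ orbitals such that the lowest energy in the span of their Slater determinants is at most $E+\delta$. The one- and two-body matrix elements can be computed to inverse polynomial accuracy in polynomial time.*

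PROOF. Apply (2.2) to an approximate ground state, with group 1 empty, $y_2=0$ and $R\ge8L$. For some $k\le N$ we obtain a $k$-electron state supported in $B(0,R/2)$ with energy at most $E+CN^2/R$. Place the other electrons in well separated balls of radius $cR/N$ in the remaining part of $[-2R,2R]^3$. Thus the Dirichlet ground state $\psi$ in this cube has energy at most $E+CN^3/R$.

Hardy's inequality bounds the norm of the potential applied to $\psi$ by $CN^2\|\psi\|_{H^1}$. The eigenvalue equation therefore gives $\|\Delta\psi\|\le\mathrm{poly}(N)$. Projecting onto the spectral subspace $\{-\Delta\le\Omega\}$ changes $\psi$ in $H^1$, and changes its energy, by at most $\mathrm{poly}(N)\Omega^{-1/2}$. The projection lies in the span of the determinants of sine modes with squared frequency at most $\Omega$. Take $R$ and $\Omega$ polynomially large.

The matrix elements are integrals in at most six dimensions. They are computed by truncating the integrable singularities and taking Riemann sums. $\square$

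By Theorem 1.1(ii), it follows that $\mathrm{NEUTRAL}(\alpha,d_0)$ is in QMA.

**3. Low-lying spectrum of a hydrogen tetrahedron.** The order of the lowest levels and the quadrupole moment are both exponentially small effects. We extract them from heat kernel traces twisted by a symmetry, which are positive integrals. Such traces were used for exchange energies by Ceperley and Jacucci [7], and our bounds on them follow the large deviation approach to tunneling of Simon [21]. That exchange can give a cluster of spins an electric moment was observed, for the Hubbard model, in [5].

In this section $\ell\to\infty$, and $D=2\sqrt2\,\ell$ is the edge length. We write $h=H+2$ for the four-electron operator on $L^2(\mathbb R^{12})$, without spin or symmetry restriction.

3.1. *The wells.* Let $e(k)$ be the lowest energy of $k$ distinguishable electrons and one proton. Then $e(0)=0$ and $e(1)=-1/2$. Moreover, $e(2)=-1+4\gamma_0$ with $\gamma_0>0$, since without the repulsion $-1$ is a simple isolated eigenvalue. Averaging over pairs and discarding part of the repulsion gives $e(k)\ge ke(2)/2$ for $k\ge2$. With $\mu=-1/2+\gamma_0$ we get

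$$(3.1)\qquad e(k)-\mu k\ge-\gamma_0+\gamma_0|k-1|,\qquad k\ge0.$$

Let $\varphi$ be the hydrogen ground state. For $w\in S_4$ put

$$\varphi_w=\prod_i\varphi(x_i-R_{w(i)}),\qquad\mathcal W_w=\{x:|x_i-R_{w(i)}|<\sqrt\ell\text{ for all }i\},\qquad\mathcal W=\bigcup_w\mathcal W_w.$$

Let $\gamma=\min(\gamma_0,1/4)$, and let $\Pi$ be the spectral projection of $h$ for $(-\infty,\gamma)$. Apply (2.2) with one proton in each group. By (3.1), $H_w+2\ge2\gamma_0$ unless $w$ is a bijection. For a bijection, $H_w+2\ge3/8$ on $\varphi_w^\perp$. Hence $\operatorname{rank}\Pi\le24$. The $\varphi_w$ are asymptotically orthonormal and $\|h\varphi_w\|\to0$. Lemma 2.1 yields

$$(3.2)\qquad\operatorname{rank}\Pi=24,\qquad\|h\Pi\|\to0,\qquad\|\mathbb 1_{\mathcal W^c}\Pi\|\to0.$$

The symmetry group of the tetrahedron permutes its vertices as the full group $S_4$. For a permutation $\sigma$ of the electrons and a symmetry $g$, let $u=(\sigma,g)$ act by $(ux)_i=gx_{\sigma^{-1}(i)}$, and put $U\psi=\psi\circ u^{-1}$. Then

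$$u\mathcal W_w=\mathcal W_{\pi_ww},\qquad U\varphi_w=\varphi_{\pi_ww},\qquad\pi_w=gw\sigma^{-1}w^{-1}.$$

Consequently $\operatorname{Ran}\Pi$ is the two-sided regular representation,

$$(3.3)\qquad\operatorname{Ran}\Pi\cong\bigoplus_\rho\rho\otimes\rho,$$

where $\rho$ runs over the irreducible representations of $S_4$. The first factor carries the electron permutations. By Schur's lemma $h$ is a scalar $E_\rho$ on each summand.

3.2. *Weighted estimates.* Let $W(y)$ be $y_1^2+y_2^2-2y_3^2$ times a smooth, compactly supported radial cutoff with values in $[0,1]$ that equals one for $|y|\le100$. Define

$$h_\varepsilon=h+\varepsilon\mathbf W,\qquad\mathbf W=\sum_iW(x_i/\ell),\qquad|\varepsilon|\le\varepsilon_0,$$

where $\varepsilon_0$ is small and independent of $\ell$.

Let $\theta$ be the indicator of the points at distance at least $\sqrt\ell$ from all protons. One-particle IMS localization on the scale $\sqrt\ell$ gives

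$$-\tfrac12\Delta-\sum_a|x-R_a|^{-1}+\tfrac12\ge\tfrac12\theta-C\ell^{-1/2}.$$

Since $W(v_a)=0$, we obtain by dropping the repulsions that

$$(3.4)\qquad h_\varepsilon\ge\sum_i\theta(x_i)\big(\tfrac12+\varepsilon W(x_i/\ell)\big)-C\ell^{-1/2}.$$

Let $\psi$ be a normalized eigenfunction of $h_\varepsilon$ with eigenvalue $\lambda=o(1)$. Apply the identity $\langle e^F\psi,(h_\varepsilon-\lambda-\frac12|\nabla F|^2)e^F\psi\rangle=0$ to bounded truncations of $F=\frac12\sum_i(|x_i|-2\ell)_+$. By (3.4) the operator in parentheses is at least $\frac14\mathbb 1_{\{F>0\}}-o(1)$. Therefore $\|e^F\psi\|\le2$. In particular $\psi$ decays exponentially, and with $B=\{\max_i|x_i|\le100\ell\}$,

$$(3.5)\qquad\int_{B^c}(1+|x|^2)|\psi|^2\,dx\le e^{-30D}.$$

3.3. *Twisted traces.* The potentials are in the Kato class, uniformly in $\ell$. Thus the kernel $p^\varepsilon_t$ of $e^{-th_\varepsilon}$ is positive and continuous, is given by the Feynman–Kac formula, and satisfies $p_1^\varepsilon(x,y)\le Ce^{-|x-y|^2/4}$; see [20, Sections B.6 and B.7]. Put

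$$(3.6)\qquad T=\lceil60D/\gamma\rceil,\qquad\mathcal Z_u(\varepsilon)=\int_Bp^\varepsilon_T(x,ux)\,dx.$$

By Hölder's inequality on path space, $\log\mathcal Z_u$ is convex. Let $\overline W(a,b)$ be the mean of $W$ on the segment $[v_a,v_b]$.

LEMMA 3.1. *Let $u=(\sigma,g)$, and assume that $\varepsilon=0$ or $W\circ g=W$.*

(i) *With $C$ independent of $\varepsilon$ and $\ell$,*

$$\mathcal Z_u(\varepsilon)\le e^{-20D}+\sum_w\exp\Big(-D\sum_{a:\,\pi_wa\ne a}\big(1+\varepsilon\overline W(a,\pi_wa)-C\varepsilon^2\big)+o(\ell)\Big).$$

(ii) *If some $\pi_w$ is a transposition, then $\mathcal Z_u(0)\ge e^{-2D-o(\ell)}$.*

(iii) *If $|\varepsilon|\le1/\ell$, then $\mathcal Z_u(\varepsilon)=\operatorname{Tr}(U\Pi_\varepsilon e^{-Th_\varepsilon})+O(e^{-20D})$, where $\Pi_\varepsilon$ is the projection for the 24 lowest eigenvalues of $h_\varepsilon$.*

PROOF. The squared Hilbert–Schmidt norm of $\mathbb 1_Be^{-h_\varepsilon}$ is at most $C\ell^{12}$. Hence, in (iii), the range of $1-\Pi_\varepsilon$ contributes at most $C\ell^{12}e^{-\gamma T/2}$ to $\mathcal Z_u=\operatorname{Tr}(\mathbb 1_Be^{-Th_\varepsilon}U\mathbb 1_B)$. On the range of $\Pi_\varepsilon$ we remove $\mathbb 1_B$ by (3.5). This proves (iii).

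For (i), write (3.6) as an integral of $\prod_jp_1^\varepsilon(x^j,x^{j+1})$ over $x^0,\dots,x^{T-1}$, with $x^T=ux^0$. Positivity and (3.2) give

$$\|\mathbb 1_{\mathcal W^c}e^{-h_\varepsilon}\|\le e^{4|\varepsilon|\|W\|_\infty}(e^{-\gamma}+o(1))\le e^{-\gamma/2}.$$

So the sequences that avoid $\mathcal W$ contribute at most $C\ell^{12}e^{-\gamma T/2}$. For sequences with $x^j\in\mathcal W$ we drop the restriction $x^0\in B$. By invariance of the kernel under $u$, their contribution is at most $\int_{\mathcal W}p_T^\varepsilon(x,ux)\,dx$. It remains to bound this integrand.

Let $\nu$ be the unit vector from $v_a$ to $v_b$, and set

$$f_{ab}(\ell y)=(1-C_1\varepsilon^2)\,\ell\Big(\nu\cdot y+\varepsilon\int_{-\infty}^0W(y+t\nu)\,dt\Big).$$

For large $C_1$ we have $|\nabla f_{ab}|^2\le1+2\varepsilon W(\cdot/\ell)$. Also,

$$f_{ab}(R_b)-f_{ab}(R_a)\ge D\big(1+\varepsilon\overline W(a,b)-C\varepsilon^2\big).$$

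Compose $f_{ab}$ with a function that has slope zero within $2\sqrt\ell$ of the four values $f_{ab}(R_c)$, and slope one elsewhere. This costs $O(\sqrt\ell)$ in the last inequality and makes the gradient vanish where $\theta=0$.

Put $f_{aa}=0$ and $F(x)=\sum_if_{w(i),\pi_ww(i)}(x_i)$. By (3.4), $h_\varepsilon-\frac12|\nabla F|^2\ge-C\ell^{-1/2}$. Differentiating the weighted norm of a solution, as in Davies' method [10], gives $\|e^Fe^{-th_\varepsilon}e^{-F}\|\le e^{Ct/\sqrt\ell}$. Using the Gaussian bound for the first and last unit of time, we conclude that

$$p_T^\varepsilon(x,y)\le\exp\big(F(x)-F(y)+O(\sqrt\ell)\big).$$

With $x\in\mathcal W_w$ and $y=ux$ this proves (i).

For (ii), let $\pi_w=(ab)$ and restrict (3.6) to $|x_i-R_{w(i)}|\le1$. Fix a large $r$, and retain only the following paths in the Feynman–Kac formula. Two electrons stay within distance $r$ of their protons throughout. The other two change places during $[0,D]$, staying within distance $r$ of two reference curves. Each curve consists of two straight pieces run at constant speed. Their corners are displaced from the midpoint of the edge by $\ell^{2/3}$, in opposite directions perpendicular to it. At time $D$ these electrons are within distance one of their new protons, and afterwards they stay within distance $r$.

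All mutual distances are then at least $c\ell^{2/3}$, so the repulsions cost a factor $e^{-o(\ell)}$. Discard every attraction except that between a resting electron and its own proton. The integral now factorizes.

For a resting electron use the Dirichlet heat kernel of $-\frac12\Delta-|x|^{-1}+\frac12$ in $B(0,r)$. On the unit ball and for $t\ge1$ it is at least $c_re^{-\eta_rt}$, where $\eta_r\to0$ as $r\to\infty$. For a moving electron the Cameron–Martin formula gives at least $c_r\exp(-D/2-CD/r^2-o(\ell))$. Its share of the shift in $h=H+2$ gives a further factor $e^{-D/2}$. Since $T=O(D)$ and $r$ is arbitrary, (ii) follows. $\square$

PROOF OF THEOREM 1.3. Let $\chi_\rho$ and $d_\rho$ be the character and dimension of $\rho$. By (3.3) and Lemma 3.1(iii),

$$\mathcal Z_{(\sigma,1)}(0)=\sum_\rho d_\rho\chi_\rho(\sigma)e^{-TE_\rho}+O(e^{-20D}).$$

If $\sigma$ moves at least three points, the left side is at most $e^{-3D+o(\ell)}$. Orthogonality of characters gives, with $\tau$ a transposition,

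$$(3.7)\qquad24e^{-TE_\rho}=\mathcal Z_{(1,1)}(0)+6\frac{\chi_\rho(\tau)}{d_\rho}\mathcal Z_{(\tau,1)}(0)+O(e^{-3D+o(\ell)}).$$

For four fermions of spin $1/2$ the allowed spatial symmetries are $[2,2]$, $[2,1,1]$ and $[1^4]$, with total spin $0$, $1$ and $2$. The corresponding ratios $\chi_\rho(\tau)/d_\rho$ are $0$, $-1/3$ and $-1$. By (3.7) and Lemma 3.1(ii), the level $[2,2]$ is strictly the lowest of the three. The fermionic ground space is therefore the second factor of $[2,2]\otimes[2,2]$. This proves (ii).

From (2.2) and (3.1) we get

$$E(k)-\mu k\ge-4\gamma_0+\gamma_0|k-4|-Ck/\ell.$$

Now $E_*-4\mu=-4\gamma_0+o(1)$, and $k\le5|k-4|$ for $k\ne4$. This proves (i).

We turn to (iii). The ground space is the two-dimensional irreducible representation of the tetrahedral group, and it has a real basis. The real symmetric matrices on it split into the trivial and the two-dimensional representation. On the other hand, $\mathbb R^3$ and $\mathcal E_0^\perp\subset\mathcal Q$ are irreducible of dimension three, and $\mathcal E_0$ is the two-dimensional representation. Schur's lemma gives (iii) with some $q\ge0$. It remains to show that $q\ne0$.

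Let $\sigma$ be a 3-cycle and let $g$ exchange the first two coordinates. Then $W\circ g=W$, and $g$ acts on the vertices as $(23)$. Each $\pi_w$ is a 4-cycle or one of $(12),(13),(42),(43)$, and these transpositions do occur. On the four corresponding edges $W=1-y_3^2$, with $y_3$ running over $[-1,1]$. Hence $\overline W=2/3$ there. For a small fixed $\varepsilon>0$, Lemma 3.1 gives

$$\mathcal Z_u(\varepsilon)\le e^{-(2+\varepsilon)D},\qquad\mathcal Z_u(0)\ge e^{-2D-o(\ell)}.$$

Put $\delta=e^{-3D}$. By convexity $\log\mathcal Z_u(\delta)-\log\mathcal Z_u(0)\le-\delta D/2$, so that

$$(3.8)\qquad\delta^{-1}\big(\mathcal Z_u(\delta)-\mathcal Z_u(0)\big)\le-e^{-2D-o(\ell)}.$$

The function $f(z)=\operatorname{Tr}(U\Pi_ze^{-Th_z})$ is holomorphic and bounded by $e^{o(\ell)}$ for $|z|\le1/\ell$. To see this, write the operator of rank 24 as a resolvent integral over the circle of radius $2\max(\|h\Pi\|,\ell^{-1/2})$. Cauchy's estimate, Lemma 3.1(iii) and (3.8) now give $f'(0)\le-e^{-2D-o(\ell)}$.

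Since $\mathbf W$ commutes with electron permutations, its compression to (3.3) has the form $\bigoplus1\otimes W_\rho$. Thus

$$f'(0)=-T\sum_\rho\chi_\rho(\sigma)\operatorname{tr}\big(\rho(g)W_\rho\big)e^{-TE_\rho}.$$

The three-dimensional characters vanish at $\sigma$. For the one-dimensional representations $W_\rho=0$, because $W$ averages to zero over the tetrahedral group. It follows that $\|W_{[2,2]}\|\ge e^{-2D-o(\ell)}$. By (3.5), removing the cutoff from $W$ changes this matrix by $O(e^{-30D})$. Without the cutoff, $\mathbf W$ is a multiple of the $A_2$-component of the quadrupole operator. Hence $q>0$. $\square$

**4. Distant molecules.** From now on we fix an integer $\ell\ge d_0$ for which Theorem 1.3 holds. Constants may depend on it. Given a configuration $(y_j,O_j)_{j\le M}$, place protons at the points $y_j+\ell O_jv_a$. Let $E_N$ be the lowest energy of this system with $N$ electrons. The following expansion is of the type proved in [2, 14]. We need it for degenerate fragments, with polynomial dependence on $M$.

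PROPOSITION 4.1. *There is $C$ such that, if all $|y_j-y_k|\ge R\ge CM^2$, then*

$$(4.1)\qquad\big|E_{4M}-ME_*-\tfrac32q^2\lambda(K)\big|\le CM^4R^{-6},$$

$$(4.2)\qquad E_N\ge E_{4M}+\mu(N-4M)\qquad\text{for all }N\ge0.$$

*Moreover, some state with all electrons in $\bigcup_jB(y_j,R/8)$ has energy at most $E_{4M}+CM^4R^{-6}$.*

PROOF. Let $N=4M$ and $A=H-ME_*$, and use (2.2) with the tetrahedra as groups. If $w$ does not assign four electrons to every group, then $H_w\ge ME_*+\gamma_*$ by Theorem 1.3(i). Otherwise the same bound holds on the complement of a space of dimension $2^M$. The assignments of the second kind differ only by permutations, so on antisymmetric functions they all impose the same $2^M$ linear conditions. Hence the spectral subspace of $A$ below $\gamma_*/2$ has dimension at most $2^M$.

Cut off the two ground states of molecule $j$ smoothly, so that its electrons lie in $B(y_j,R/8)$, and orthonormalize. By exponential decay and elliptic regularity the change is $O(e^{-cR})$ in $H^2$, also with polynomial weights. Let $P$ project onto the span of the antisymmetrized products. Different assignments of electrons to molecules have disjoint supports, so we may compute with ordinary tensor products. On these, $A$ acts as $\sum_{j<k}I_{jk}+O(Me^{-cR})$, where $I_{jk}$ is the Coulomb interaction of molecules $j$ and $k$.

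Expand $I_{jk}$ in the displacements from $y_j$ and $y_k$. Both total charges vanish, so $\|I_{jk}P\|\le CR^{-3}$ and $\|AP\|\le CM^2R^{-3}$. In $PI_{jk}P$ the terms of degree at most one in either molecule are exponentially small, by Theorem 1.3(iii). The only other term of total degree at most four has degree two in each molecule. By (1.2),

$$PI_{jk}P=\tfrac32q^2\langle Q_j,\Gamma(y_j-y_k)Q_k\rangle+O(R^{-6}).$$

Lemma 2.1 gives (4.1) and the last assertion.

For general $N$, (2.2) and Theorem 1.3(i) give

$$E_N\ge ME_*+\mu(N-4M)+\gamma_*|N-4M|-CNM/R.$$

If $N\ne4M$, then $N\le(4M+1)|N-4M|$. Together with $E_{4M}\le ME_*+CM^2R^{-3}$ this proves (4.2). $\square$

**5. Interacting quadrupoles.** The idea of this section is to switch off all direct couplings and to replace them by couplings through a medium. We first build composite qubits that do not interact, to leading order, when they lie on a line with direction

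$$e=(1,1,1)/\sqrt3.$$

We then surround the line with polarizable pairs of sites, whose density encodes the desired couplings.

5.1. *Dimers and clusters.* Let $\Pi_O$ be the orthogonal projection of $\mathcal Q$ onto $O\mathcal E_0O^{\mathsf T}$. The icosahedral rotation group $\mathcal I$ has 60 elements and acts irreducibly on $\mathcal Q$. Hence

$$(5.1)\qquad\sum_{O\in\mathcal I}\Pi_O=24.$$

A *dimer* with center $y$, orientation $O$ and size $s$ consists of the two sites $y\pm sOe/2$, both with rotation $O$. By (1.2), the quadratic form of $\Gamma(e)$ on $\mathcal E_0$ is $-7/3$ times the inner product. The Hamiltonian of the dimer is therefore $-\frac73s^{-5}(X\otimes X+Z\otimes Z)$.

Its ground state is $\Omega=(|00\rangle+|11\rangle)/\sqrt2$, and its gap is $\frac{14}3s^{-5}$. Each single $X$ or $Z$ has expectation zero in $\Omega$. The two vectors $(X^a\otimes1+1\otimes X^a)\Omega$ are orthogonal, have norm two and belong to the first excited level. Thus, if $Q$ is the total quadrupole and $G$ the reduced resolvent,

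$$(5.2)\qquad\big\langle\Omega,\langle\Phi,Q\rangle\,G\,\langle\Phi',Q\rangle\,\Omega\big\rangle=\tfrac67s^5\langle\Phi,\Pi_O\Phi'\rangle,\qquad\Phi,\Phi'\in\mathcal Q.$$

Every Hamiltonian (1.3) is real and commutes with the real orthogonal matrix $\bigotimes_j(iY_j)$, which reverses the sign of each $Q_j$. If the number of sites is odd, this matrix has square $-1$, so all eigenvalues have even multiplicity.

A *cluster* is a configuration with an odd number of sites and a two-dimensional ground space. In a real orthonormal basis of that space its total quadrupole is real, symmetric and traceless. It therefore equals $X^1\Lambda_1+X^2\Lambda_2$ for some $\Lambda_1,\Lambda_2\in\mathcal Q$. We call $\Lambda=(\Lambda_1,\Lambda_2)$ the *moments* of the cluster. Dilations do not change them.

LEMMA 5.1. *There is a cluster, with real algebraic sites, rotations and moments, such that*

$$(5.3)\qquad\langle\Lambda_a,\Gamma(e)\Lambda_b\rangle=0,\qquad a,b=1,2,$$

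*and the four functions $x\mapsto\langle\Gamma(x)\Lambda_a,\Gamma(e)\Lambda_b\rangle$ are linearly independent.*

PROOF. *Step 1: symmetry.* By (1.2), $\Gamma(e)$ has eigenvalues $6$, $-4$ and $1$ on the subspaces of $\mathcal Q$ with angular momentum $0$, $\pm1$ and $\pm2$ about $e$. Let $\varrho$ be the rotation by $2\pi/3$ about $e$. Call a cluster *symmetric* if $\varrho$ permutes the pairs $(y_j,O_j\mathcal E_0O_j^{\mathsf T})$. A single site at the origin with $O=I$ is symmetric.

Every isometry of the span of $X,Z$ is a conjugation by a real orthogonal matrix. For a symmetric cluster, $\varrho$ is therefore implemented by a real symmetry of $K$, and the span $\mathcal E$ of the moments is $\varrho$-invariant. Suppose that $\mathcal E$ is a plane. Since $\varrho$ has order three and fixes only a line in $\mathcal Q$, it acts on $\mathcal E$ as a rotation of order three. Thus the form of $\Gamma(e)$ on $\mathcal E$ is a multiple $\tau(\mathcal E)$ of the inner product. We need $\tau=0$.

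We have $\tau(\mathcal E_0)=-7/3$. Every nonzero vector of $\mathcal E_0$ has no component with eigenvalue $6$, and hence has a nonzero component with eigenvalue $1$. So we can fix $c>0$ with $\tau(\exp(c\Gamma(e))\mathcal E_0)>0$.

*Step 2: a shell of dimers.* On the unit sphere the entries of $\Gamma$ are spherical harmonics of degree four. Their mean over six equally spaced directions at angle $\pi/4$ from $e$ is therefore $P_4(1/\sqrt2)\Gamma(e)=-\frac{13}{32}\Gamma(e)$, where $P_4$ is the Legendre polynomial.

Near each of two adjacent such directions choose 60 distinct centers, with the orientations in $\mathcal I$. Add their images under $\varrho$ and $\varrho^2$, and dilate. By (5.1) we obtain a $\varrho$-invariant family $(y_p,O_p)$ for which

$$S=-\sum_p\Pi_{O_p}\Gamma(y_p)$$

is as close to $\Gamma(e)$ as we wish. Fix one for which the form of $\Gamma(e)$ is positive on $\exp(cS)\mathcal E_0$.

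Place dimers of size $s$ at these centers, and place at the origin an auxiliary qubit with quadrupole $X^1\Lambda_1+X^2\Lambda_2$. The interaction $V$ between these objects stays bounded as $s\to0$. For small $s$, the two lowest eigenvalues are therefore separated from the others, and they coincide because the number of qubits is odd. Orthonormal ground states are given by $(1-GV)(\phi\otimes\Omega\otimes\cdots\otimes\Omega)+O(s^{10})$, where $\phi$ runs over a basis of the qubit. By (5.2), the new moments $\Lambda'$ satisfy

$$(5.4)\qquad\|\Lambda'-(1+tS)\Lambda\|\le Ct^{6/5},\qquad t=\tfrac{12}7s^5\le t_0.$$

Here $C$ and $t_0$ depend only on the shell and on a bound for $\|\Lambda\|$.

Now replace the auxiliary qubit by a symmetric cluster with moments $\Lambda$, contracted towards the origin. As the contraction factor tends to zero, the gap of the cluster tends to infinity and its coupling to the shell converges to that of its total quadrupole. The low eigenvalues and their projections converge to those just found, uniformly for $t$ in a given interval $[t_1,t_0]$ with $t_1>0$. For a small contraction factor we thus get a continuous family of symmetric clusters, indexed by $t\in[t_1,t_0]$, which satisfy (5.4) with $2C$ in place of $C$.

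*Step 3: reaching $\tau=0$.* Start with a single site and add $j$ shells in succession, each with $t=c/j$. By (5.4) and the discrete Gronwall inequality, the moments after $i\le j$ steps are $\exp(itS)(A_1,A_2)+O(j^{-1/5})$. For large $j$ they span a plane throughout, and $\tau>0$ at the end.

At each step that starts with $\tau<0$, choose $t_1<c/j$ so small that (5.4) keeps $\tau$ negative at $t=t_1$. At the first step that ends with $\tau\ge0$, the intermediate value theorem in $t$ gives a cluster satisfying (5.3).

*Step 4: independence.* Take $e$ as the third coordinate axis and regard elements of $\mathcal Q$ as quadratic polynomials. The eigenvectors of $\varrho$ in the complexification of $\mathcal E$ are

$$\Lambda_+=\xi x_3(x_1+ix_2)+\eta(x_1-ix_2)^2$$

and its conjugate $\Lambda_-$. Since $\tau=0$, we have $\xi\eta\ne0$.

By (1.2), the polynomial $|x|^9\langle\Gamma(x)Q,Q'\rangle$ equals $\frac{35}2Q(x)Q'(x)$ on the complex cone $x\cdot x=0$. Put $x_3=1$, $x_1+ix_2=\zeta$ and $x_1-ix_2=-1/\zeta$. Then

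$$\begin{aligned}\Lambda_+&=\xi\zeta+\eta\zeta^{-2},&\Gamma(e)\Lambda_+&=-4\xi\zeta+\eta\zeta^{-2},\\ \Lambda_-&=-\bar\xi\zeta^{-1}+\bar\eta\zeta^2,&\Gamma(e)\Lambda_-&=4\bar\xi\zeta^{-1}+\bar\eta\zeta^2.\end{aligned}$$

The two products $\Lambda_\pm\cdot\Gamma(e)\Lambda_\pm$ are nonzero, with exponents congruent to $2$ and to $1$ modulo three, respectively. The two mixed products have exponents divisible by three. They have the same constant term $4|\xi|^2+|\eta|^2$, while their coefficients of $\zeta^3$ are $\xi\bar\eta$ and $-4\xi\bar\eta$. Hence the four products are independent.

Finally, for a fixed number of sites all the required conditions are semialgebraic over the real algebraic numbers. By the Tarski–Seidenberg principle they have an algebraic solution. $\square$

5.2. *The polarizable medium.* Fix the cluster of Lemma 5.1, and put $z_m=me$. We wish to produce the Hamiltonians

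$$(5.5)\qquad H_J=\sum_{1\le m<m'\le n}\ \sum_{a,b=1,2}J^{ab}_{mm'}X^a_mX^b_{m'},$$

where $|J^{ab}_{mm'}|\le1$, and $J^{ab}_{mm'}=0$ when $m'-m$ exceeds a fixed range $r$. The next lemma concerns products of derivatives of harmonic functions, as does Calderón's linearized inverse problem [6]. We need nonnegative weights and polynomial bounds.

LEMMA 5.2. *Given $J$ and $\delta\in(0,1)$, one can compute in polynomial time points $y_p$, rotations $O_p\in\mathcal I$ and a number $\kappa\ge1$ such that, for all $m<m'$ and all $a,b$,*

$$(5.6)\qquad\Big|\kappa^{-1}\sum_p\big\langle\Gamma(y_p-z_m)\Lambda_a,\Pi_{O_p}\Gamma(y_p-z_{m'})\Lambda_b\big\rangle+J^{ab}_{mm'}\Big|\le\delta.$$

*The running time, the number of points, $\kappa$, all $|y_p|$, and the inverse distances between the points $y_p,z_m$ are $\mathrm{poly}(n/\delta)$.*

PROOF. Put $F^{ab}_{mm'}(x)=\langle\Gamma(x-z_m)\Lambda_a,\Gamma(x-z_{m'})\Lambda_b\rangle$. It is enough to obtain the error $C\delta$.

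*Step 1: recovering one coefficient.* Let $F=\sum c^{ab}_{mm'}F^{ab}_{mm'}$ be a finite real combination, with integers $m<m'$. Fix $1\le k\le r$. The four functions $F^{ab}_{0k}$ are linearly independent, because their leading singularities at the origin are, by Lemma 5.1. Choose four points off the line $\mathbb Re$ at which their values form an invertible matrix.

Let $y$ be one of these points, and let $d>0$ be its distance from the line. The function $\zeta\mapsto F^{ab}_{mm'}(y+\zeta e)$ is a polynomial times

$$\big((\zeta+y\cdot e-m)^2+d^2\big)^{-9/2}\big((\zeta+y\cdot e-m')^2+d^2\big)^{-9/2}.$$

Different sites have different branch points. Fix a loop based at $\zeta=0$ that winds once around one branch point of site $0$ and around no other. Fix a similar loop for site $k$. Let $\mathcal M_0,\mathcal M_k$ denote continuation along these loops. The operator $\mathcal M_j$ changes the sign of $F^{ab}_{mm'}$ exactly when $j\in\{m,m'\}$. With $f(\zeta)=F(y+\zeta e)$ we get

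$$(5.7)\qquad\tfrac14\big((1-\mathcal M_0)(1-\mathcal M_k)f\big)(0)=\sum_{a,b}c^{ab}_{0k}F^{ab}_{0k}(y).$$

On discs of a fixed radius centered on these loops, every branch of $f$ is bounded by $C\|c\|_1$. Apply the two-constants theorem on the first disc, and the three-circles theorem along a finite chain of discs. This bounds the left side of (5.7) by $C\|c\|_1^{1-\vartheta}\sup_{[-1,1]}|f|^\vartheta$, with $C$ and $\vartheta\in(0,1)$ independent of $c$.

Invert the matrix of values and translate along the line. For combinations with $1\le m<m'\le n$ we obtain

$$\max_{m'-m\le r}|c^{ab}_{mm'}|\le C\|c\|_1^{1-\vartheta}\sup_\Sigma|F|^\vartheta.$$

Here $\Sigma\subset B(0,Cn)$ is compact, and its distance from $\mathbb Re$ is bounded below independently of $n$.

*Step 2: a signed density.* By Young's inequality,

$$|c\cdot J|\le\delta\|c\|_1+(Cn/\delta)^{1/\vartheta}\sup_\Sigma|F|.$$

Apply the Hahn–Banach theorem to the functional $(c,F)\mapsto-c\cdot J$, defined on a subspace of $\ell^1\oplus C(\Sigma)$. It gives a signed measure $\nu$ on $\Sigma$, of total variation $\mathrm{poly}(n/\delta)$, such that

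$$(5.8)\qquad\Big|\int F^{ab}_{mm'}\,d\nu+J^{ab}_{mm'}\Big|\le\delta\qquad\text{for all }m<m',\ a,b.$$

The integrands are uniformly Lipschitz near $\Sigma$. After mollification on an inverse polynomial scale, (5.8) holds with $2\delta$, and $\nu$ has a density bounded by some $\beta=\mathrm{poly}(n/\delta)$.

*Step 3: positivity.* We claim that a uniform medium contributes almost nothing. For $L\ge Cn$ let $\mathcal D=B(0,L)\setminus\bigcup_mB(z_m,1/L)$. The claim is that

$$(5.9)\qquad\Big|\int_{\mathcal D}F^{ab}_{mm'}\,dx\Big|\le CnL^{-3},\qquad m\ne m'.$$

By (1.2), $\Gamma(x-z_m)\Lambda_a=\frac16\nabla^2u$, where $u$ is a harmonic multipole of degree two centered at $z_m$. Define $u'$ in the same way for $(m',b)$. Then

$$36F^{ab}_{mm'}=\operatorname{div}\Big(\sum_i\partial_iu\,\nabla\partial_iu'\Big).$$

The flux through the small sphere about $z_m$ is a rotation invariant bilinear form in $\Lambda_a$ and in the function $u'$, which is harmonic in the ball. By Schur's lemma, only the part of $u'$ of degree two about $z_m$ can contribute. Its first derivatives are spherical harmonics of degree one, whereas those of $u$ have degree three. So this flux is zero, and the same holds at $z_{m'}$. The flux through the outer sphere is $O(L^{-7})$. The other excluded balls change the integral by $O(nL^{-3})$. This proves (5.9).

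Add $\beta\mathbb 1_{\mathcal D}\,dx$ to $\nu$, with $L=\mathrm{poly}(n/\delta)$ sufficiently large. The result is a *nonnegative* measure on $\mathcal D$, of polynomial mass, that satisfies (5.8) with $3\delta$.

*Step 4: discretization.* The functions $F^{ab}_{mm'}$ and their gradients are polynomially bounded near $\mathcal D$. Moving the mass to a grid of inverse polynomial mesh therefore preserves (5.8) with $4\delta$. Nonnegative grid weights of polynomial mass and with error $5\delta$ can then be found by linear programming.

Round the weights to multiples of $1/\kappa'$, with $\kappa'$ a polynomially large integer. Replace each unit $1/\kappa'$ by 60 points carrying the orientations in $\mathcal I$. Put these points within a sufficiently small inverse polynomial distance of their grid point, at inverse polynomial mutual distances. By (5.1) we obtain (5.6), with $\kappa=24\kappa'$ and error $C\delta$. $\square$

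5.3. *Spin chains.* The next lemma uses the perturbation gadgets of Oliveira and Terhal [16]. See [3, 4, 8] for their parallel use and for the removal of $Y$. We give them explicitly in order to check that the range stays bounded.

LEMMA 5.3. *For some fixed $r$ the energy problem for (5.5), with $b-a$ inverse polynomial, is QMA-hard.*

PROOF. By Theorem 1.1(i) we may start from a real combination of Pauli strings of bounded range on a chain of qubits. Interleave a reference chain and add the penalty $\sum_j(1-Y_jY_{j+1})$ on it, with a polynomially large weight. Multiply each string containing an odd number of $Y$'s by the $Y$ of a neighboring reference qubit. The reference operators are conserved. The two sectors without penalty give the original Hamiltonian and its complex conjugate, so the lowest eigenvalue is unchanged.

Every string is now, up to sign, the product of a string of $X$'s and a string of $Z$'s that commute.

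Let $A,B$ be commuting Hermitian Pauli strings. To replace a term $cAB$, insert a new qubit $w$ next to it and use

$$\Delta|1\rangle\langle1|_w+\Delta^{1/2}\big(A-\tfrac c2B\big)X_w+1+\tfrac{c^2}4.$$

To replace a term $cABC$, with three factors from $\{X,Z\}$ on distinct qubits, use

$$\Delta|1\rangle\langle1|_w+\Delta^{2/3}\Big((A+B)X_w+\tfrac c2C|1\rangle\langle1|_w\Big)+\Delta^{1/3}(A+B)^2-cC.$$

Apply either replacement to any number of terms at once, with $H_0=\Delta\sum_w|1\rangle\langle1|_w$. In the terms of (2.1) only one new qubit is ever excited. Thus (2.1) reproduces the original lowest eigenvalue up to $\mathrm{poly}\cdot\Delta^{-1/3}$.

One round of the first gadget removes all $Y$'s. Each further round reduces a weight $k\ge4$ to $\lceil k/2\rceil+1$. The second gadget then reduces weight three to two. The number of rounds is bounded, and each adds boundedly many qubits per site. Hence the range stays bounded and the coefficients stay polynomial.

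It remains to remove the one-qubit terms. Interleave another reference chain with a large penalty $\sum_j(1-Z_jZ_{j+1})$, and multiply each such term by a neighboring reference $Z$. The two sectors without penalty are conjugate under $\bigotimes Y$. Finally, subtract the constant term and rescale. $\square$

PROOF OF THEOREM 1.4. Take an instance $H_J$ from Lemma 5.3, and apply Lemma 5.2 with $n^2\delta$ a small multiple of its threshold gap. Put a dimer of size $s$ and orientation $O_p$ at each $y_p$. Put a copy of the cluster, contracted by the factor $s^6$, at each $z_m$. In this proof "poly" does not depend on $s$.

Let $H_0$ be the sum of the internal Hamiltonians of these objects, each minus its ground state energy. Let $V$ be their mutual interaction. For small inverse polynomial $s$, the gap of $H_0$ is $\frac{14}3s^{-5}$ and $\|V\|\le\mathrm{poly}$. Lemma 2.2 reduces the problem to $P(V-VGV)P$, with error $\mathrm{poly}\cdot s^{10}$.

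Every term of $PVP$ that involves a dimer vanishes. By (5.3), the terms between clusters sum to at most $\mathrm{poly}\cdot s^6$ in norm.

In $PVGVP$ we may evaluate $\Gamma$ at the centers of the objects, at a cost of $\mathrm{poly}\cdot s^6$. Intermediate states with an excited cluster contribute $\mathrm{poly}\cdot s^{30}$. An interaction between two dimers excites both of them and contributes an explicit scalar. An interaction between a cluster and a dimer excites that dimer only. By (5.2), these last terms give

$$\tfrac67s^5\sum_p\langle\Phi_p,\Pi_{O_p}\Phi_p\rangle,\qquad\Phi_p=\sum_{m,a}X^a_m\,\Gamma(y_p-z_m)\Lambda_a.$$

The terms with $m=m'$ are scalars, since $X$ and $Z$ anticommute. For the others we use (5.6). Altogether,

$$(5.10)\qquad\lambda(K)=c_0+\tfrac{12}7\kappa s^5\big(\lambda(H_J)+O(n^2\delta)\big)+O(\mathrm{poly}\cdot s^6).$$

Here $c_0$ is a sum of polynomially many explicit numbers, and can be computed to inverse polynomial accuracy.

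A sufficiently small inverse polynomial $s$ makes both errors a small fraction of the resulting threshold gap. Finally, $K$ is Lipschitz in the sites and rotations, with a polynomial constant. We may therefore round the sites to rational points and, using rational quaternions, the rotations to rational rotations. $\square$

**6. Complexity of the ground state energy.** We now combine the preceding results.

PROOF OF THEOREM 1.2. Membership in QMA was proved in Section 2.3.

The reduction needs the numbers $E_*$ and $q$ to inverse polynomial accuracy. For the fixed tetrahedron, Lemma 2.4 gives a real matrix of size $\mathrm{poly}(1/\delta)$. From it we compute $E_*$ up to $O(\delta)$, together with a real unit vector of energy $E_*+O(\delta)$. By the spectral gap this vector is within $O(\sqrt\delta)$ of a real unit ground state. In every such state the expected quadrupole has norm $q$, because $\langle X\rangle^2+\langle Z\rangle^2=1$. Truncating the quadrupole operator at radius $\delta^{-1/8}$ and using exponential decay, we obtain $q$ up to $O(\delta^{1/4})$.

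Take an instance from Theorem 1.4 with $M$ sites and thresholds $a_0<b_0$. We may assume that the thresholds are polynomially bounded, as $\|K\|$ is. Dilate the sites by an integer $t$ and place tetrahedra as in Section 4. The protons have rational coordinates, and (4.1) gives

$$E_{4M}=ME_*+\tfrac32q^2t^{-5}\lambda(K)+O(\mathrm{poly}\cdot t^{-6}).$$

For polynomially large $t$ we can thus compute rationals $a_1<b_1$, with $g=b_1-a_1$ inverse polynomial, such that

$$\lambda(K)\le a_0\ \Rightarrow\ E_{4M}\le a_1,\qquad\lambda(K)\ge b_0\ \Rightarrow\ E_{4M}\ge b_1.$$

We may also arrange that, in the first case, the compactly supported state of Proposition 4.1 has energy at most $a_1$.

To enlarge the gap, take $k$ translates of this system at mutual distances at least $R'$, where $R'$ is much larger than its diameter. The new system has $N=4Mk$ protons. Let $E$ be its energy with $N$ electrons. Lemma 2.3 and (4.2) give

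$$E\ge kE_{4M}-CN^2/R'.$$

If $\lambda(K)\le a_0$, the antisymmetrized product of the compactly supported states gives $E\le ka_1+CN^2/R'$.

Choose $k$ polynomially large with $k^\alpha\ge8M/g$, and then $R'$ polynomially large with $CN^2/R'\le kg/4$. The thresholds

$$a=ka_1+kg/4,\qquad b=kb_1-kg/4$$

separate the two cases, and $b-a=kg/2\ge N^{1-\alpha}$. All coordinates are polynomially bounded, and all distances between protons are at least $d_0$. $\square$
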